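\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathcal{S}}

\begin{document}

\title{Multiplication tables for arbitrary sets of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be an arbitrary set of primes, and let $\S$ be the set of integers up to $N$ composed of primes in $Q$. Assuming only that $\S$ has the size predicted by the sieve, we find the order of magnitude of its $k$-fold product set for every $k\ge2$. We do the same for the product of two different such sets. The answer is given by the maximum of a Poisson random walk. It shows that the phase transition at density $1/\log 4$ is governed by Kolmogorov's integral test, and that Ford's factor $(\log\log N)^{-3/2}$ can turn into $\exp(-c(\log\log N)^{1/3})$. For $k$ unrelated sets of primes and arbitrary side lengths, we find the size of the table up to a factor $\exp(O(\sqrt{\log\log N}))$. A main tool is a repulsion estimate for a Poisson process under an arbitrary barrier.
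\end{abstract}
\maketitle

\section{Introduction}

Erd\H{o}s \cite{Er} asked how many distinct integers appear in the $N\times N$ multiplication table. The order of magnitude was found by Ford.

\begin{theorem}[Ford \cite{F}, 2008]\label{ford}
For $N\ge3$ we have
\[
\#\{ab:a,b\le N\}\asymp\frac{N^2}{(\log N)^{\mathcal E}(\log\log N)^{3/2}},\qquad \mathcal E=1-\frac{1+\log\log2}{\log2}.
\]
\end{theorem}

Koukoulopoulos obtained the order for $k$ factors of equal size \cite{K1}. He later allowed arbitrary side lengths when $k\le6$, with partial results for larger $k$ \cite{K2}. Green and Sawhney \cite{GS} have proved an asymptotic formula for the permutation analogue of Theorem \ref{ford}, and have announced one for the integers.

Another line of work restricts the prime factors. For a set of primes $Q$, put
\[
\S_Q(N):=\{n\le N: p\mid n\implies p\in Q\}.
\]
Ford \cite{Fr} found the order of $|\S_Q(N)\cdot\S_Q(N)|$ when $Q$ consists of all primes above a given bound. Schlitt \cite{S} found it when $\#(Q\cap[1,t])=\delta t/\log t+O(t/\log^2t)$. He discovered that the table has the full order $|\S_Q(N)|^2$ exactly when $\delta<1/\log4$.

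In all of these cases $\sum_{p\in Q,\,p\le t}1/p$ is essentially a linear or piecewise linear function of $\log\log t$, and the proofs rest on estimates for order statistics above straight lines. Our purpose is to solve the problem with no regularity assumption on $Q$.

One always has
\[
|\S_Q(N)|\ll U_Q(N):=\frac N{\log N}\exp\Big(\sum_{p\in Q,\ p\le N}\frac1p\Big).
\]
Our hypothesis is that \emph{the sieve works} in the sense of \cite{GKM}, that is,
\begin{equation}\label{H}
|\S_Q(N)|\ge\eta\,U_Q(N)
\end{equation}
for a fixed $\eta>0$. This holds if $Q$ has positive lower relative density (Lemma \ref{size}). By a theorem of Matom\"aki and Shao \cite{MS}, it also holds for large $N$ if the primes of $Q\cap(N^{1/v},N]$ have reciprocal sum at least $1+\epsilon$, with $v$ and $\epsilon>0$ fixed. In particular, it places no restriction on the primes of size $N^{o(1)}$.

Fix $k\ge2$ and let $\rho:=k^{1/(k-1)}$. Divide the primes into the \emph{scales}
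\[
D_1:=\{p:\log p\le\rho\},\qquad D_j:=\{p:\rho^{j-1}<\log p\le\rho^j\}\quad(j\ge2),
\]
and write $\lambda_j(Q):=\sum_{p\in Q\cap D_j}1/p$. Let $X_1,X_2,\dots$ be independent Poisson variables with means $\mu_j:=k\lambda_j(Q)$. Define
\begin{equation}\label{walk}
W_j:=\sum_{1\le i\le j}(X_i-1),\qquad M:=\sup_{j\ge0}W_j,\qquad\Phi_k(Q):=\E\,k^{-M}.
\end{equation}
Thus $\Phi_k(Q)\asymp_k\E\min_{t\ge e}(\log t)^{k-1}k^{-\omega(t)}$, where $\omega(t)$ counts the prime factors up to $t$ in the Poisson model for a product of $k$ integers composed of primes in $Q$.

\begin{theorem}\label{main}
Let $k\ge2$, $\eta>0$ and $K\ge2$, and let $N_1,\dots,N_k$ be sufficiently large in terms of these. For each $i$, let $Q_i$ be a set of primes up to $N_i$ such that $\S_i:=\S_{Q_i}(N_i)$ satisfies \eqref{H}. Suppose that
\begin{equation}\label{sun}
\sum_{\substack{p\text{ lies in at least two}\\ \text{but not all of the }Q_i}}\frac1p\le K.
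\end{equation}
Then
\[
|\S_1\cdots\S_k|\asymp_{k,\eta,K}|\S_1|\cdots|\S_k|\cdot\Phi_k(Q_1\cap\dots\cap Q_k).
\]
\end{theorem}

Condition \eqref{sun} is vacuous when $k=2$, and also when the $Q_i$ are all equal. The hypothesis \eqref{H} cannot be dropped. Indeed, let $Q$ be the set of primes in $(P,2P]$ and let $N=(2P)^r$. As $P\to\infty$ we have $|\S_Q(N)\cdot\S_Q(N)|\sim\binom{2r}r^{-1}|\S_Q(N)|^2$, whereas $\Phi_2(Q)\to1$.

Without \eqref{sun} we do not obtain the exact order, but we still find the correct power of the logarithm. Let $L$ be the least positive integer such that the second largest of the $N_i$ is at most $\exp(\rho^L)$. A \emph{flag} is a sequence $\pi=(\pi_j)_{j\ge1}$ of partitions of $\{1,\dots,k\}$ in which $\pi_{j+1}$ refines $\pi_j$, and $\pi_j$ consists of singletons for $j>L$. Put
\[
|\pi|:=(\log\rho)\sum_{j\ge1}(k-\#\pi_j),\qquad\pi(p):=\pi_j\quad(p\in D_j).
\]
An \emph{intensity} is a family $x=(x_{p,i})$ of non-negative numbers with $x_{p,i}=0$ for $p\notin Q_i$. Write $x_{p,B}:=\sum_{i\in B}x_{p,i}$ and $f(t):=t\log(e/t)$, with $f(0)=0$. Define
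\[
\Psi(x,\pi):=|\pi|+\sum_p\frac1p\sum_{B\in\pi(p)}f(x_{p,B}),\qquad\Gamma:=\max_x\min_\pi\Psi(x,\pi).
\]
The function being maximized is concave in $x$.

\begin{theorem}\label{general}
Under the hypotheses of Theorem \ref{main}, with \eqref{sun} omitted, we have
\[
|\S_1\cdots\S_k|=\exp\big(\Gamma+O_{k,\eta}(\sqrt L)\big)\prod_{i=1}^k\frac{N_i}{\log N_i}.
\]
\end{theorem}

We now draw some consequences of Theorem \ref{main}. Write
\[
r_k(N):=\frac{\#\{a_1\cdots a_k:a_i\in\S_Q(N)\}}{|\S_Q(N)|^k},\qquad\delta_k:=\frac{k-1}{k\log k}=\frac1{k\log\rho}.
\]
The first consequence is a closed formula for the exponent. Let
\[
G(\mu):=\max_{0\le\alpha\le1}\big\{\mu(1-k^{-\alpha})-\alpha\log k\big\},
\]
so that $G(\mu)=0$ for $\mu\le1$ and $G(\mu)=\mu-1-\log\mu$ for $1\le\mu\le k$.

\begin{cor}\label{concave}
Let $N$ be large, let $Q\subseteq[1,N]$ satisfy \eqref{H}, and put $L=\lceil\log\log N/\log\rho\rceil$. Let $\hat\mu_1\ge\dots\ge\hat\mu_L$ be the increments of the least concave majorant of $j\mapsto\mu_1+\dots+\mu_j$ on $\{0,\dots,L\}$. Then
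\[
r_k(N)=\exp\Big(-\sum_{j\le L}G(\hat\mu_j)+O_{k,\eta}\big((\log\log N)^{1/3}\big)\Big).
\]
The error term is best possible.
\end{cor}

Call $Q$ \emph{admissible} if \eqref{H} holds for some fixed $\eta$ and all large $N$. In the next three corollaries the implied constants may depend on $k$ and $Q$. Sets whose product set has nearly maximal size are studied in \cite{Fe,SX,S}, and we can decide exactly when an admissible $Q$ gives a table of full order.

\begin{cor}\label{test}
Let $Q$ be admissible. If the walk \eqref{walk} attached to the whole of $Q$ is almost surely bounded above, then $r_k(N)\asymp1$. Otherwise $r_k(N)\to0$. In particular, suppose that for large $t$
\[
\sum_{p\in Q,\ p\le t}\frac1p=\delta_ku-\psi(u)\sqrt{\delta_ku/k}+O(1),\qquad u=\log\log t,
\]
where $\psi$ is non-decreasing and $1\le\psi(u)\le\log u$. Then
\[
r_k(N)\asymp1\iff\int^\infty\psi(u)e^{-\psi(u)^2/2}\,\frac{du}u<\infty.
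\]
\end{cor}

For example, suppose that the reciprocal sum is $u/\log4-c\sqrt{u\log\log u}+O(1)$ with $c>0$. Then $r_2(N)\asymp1$ if and only if $c>1/\sqrt{\log4}$.

\begin{cor}\label{density}
Let $Q$ be admissible, with $\sum_{p\in Q,\,p\le t}1/p=\delta\log\log t+O(1)$ and $0<\delta\le1$. Then
\[
r_k(N)\asymp\begin{cases}1,&\delta<\delta_k,\\(\log\log N)^{-1/2},&\delta=\delta_k,\\(\log N)^{-k(\delta-\delta_k-\delta_k\log(\delta/\delta_k))}(\log\log N)^{-3/2},&\delta>\delta_k.\end{cases}
\]
\end{cor}

The case $\delta=1$ is due to Ford and Koukoulopoulos. The case $k=2$ is due to Schlitt, whose explicit estimate is also uniform in $\delta$. Our proof uses none of these results. Since $\delta_4>1/2>\delta_5$, the $k$-fold table for the primes $p\equiv1\pmod4$ has full order exactly when $k\le4$.

Finally, let $H_Q(x,y,2y)$ count the $n\in\S_Q(x)$ with a divisor in $(y,2y]$.

\begin{cor}\label{div}
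If $Q$ is admissible and $y_0(Q)\le y\le\sqrt x$, then
\[
H_Q(x,y,2y)\asymp|\S_Q(y)|\,|\S_Q(x/y)|\,\Phi_2(Q\cap[1,y]).
\]
\end{cor}

\begin{remark}
The only facts about the primes used for Theorems \ref{main} and \ref{general} and Corollary \ref{density} are
\begin{equation}\label{cheb}
p\ge1+1/K,\qquad\sum_{p\le t}\log p\le Kt\quad(t>0).
\end{equation}
We prove these three results for any system of Beurling primes satisfying \eqref{cheb}, with integers counted as formal products and constants depending on $K$.

This covers ideals in number fields, and also thin sets of rational primes. For instance, let $Q$ be the set of primes of the form $a^2+b^4$. Friedlander and Iwaniec \cite{FI} showed that
\[
\sum_{p\in Q,\ p\le t}\log p=\tfrac43\delta\,t^{3/4}\Big(1+O\Big(\frac{\log\log t}{\log t}\Big)\Big),\qquad\delta=\frac3\pi\int_0^1\sqrt{1-s^4}\,ds=0.8346\ldots.
\]
Corollary \ref{density}, applied to the system $\{p^{3/4}:p\in Q\}$, gives $r_2(N)\asymp(\log N)^{-0.0161\ldots}(\log\log N)^{-3/2}$.
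\end{remark}

\subsection*{Outline of the proof of Theorems \ref{main} and \ref{general}}
Write $U_i:=U_{Q_i}(N_i)$, $F:=\prod_iN_i/\log N_i$ and $Q:=\bigcap_iQ_i$. We prove two propositions.

\begin{proposition}\label{LB}
Assume \eqref{H} for each $i$. Then $|\S_1\cdots\S_k|\ge Fe^{\Gamma-O(\sqrt L)}$. If \eqref{sun} also holds, then $|\S_1\cdots\S_k|\gg U_1\cdots U_k\,\Phi_k(Q)$.
\end{proposition}

\begin{proposition}\label{UB}
For any sets of primes $Q_i\subseteq[1,N_i]$, we have
\[
|\S_1\cdots\S_k|\ll\min\big\{U_1\cdots U_k\,\Phi_k(Q),\ L^{2k-2}Fe^\Gamma\big\}.
\]
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
By \eqref{H} and Lemma \ref{size} we have $|\S_i|\asymp U_i$. Now combine the two propositions.
\end{proof}

\subsubsection*{Lower bounds}
We adjoin one prime to each of $k$ random integers, and bound the number of competing factorizations of their product. These factorizations are sorted by flags. A small fractional moment bounds their number by $k^M$ times a power of a sum of the shape $\sum_j\rho^{-\beta(M-W_j)}$.

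The main difficulty is to show that this sum is bounded under the measure weighted by $k^{-M}$. For arbitrary $Q$ we know neither where the maximum lies nor the probability of staying below it, so there is no ballot theorem to apply. Theorem \ref{repulsion} avoids these questions. Its proof moves Poisson points from one near-maximum to another, which yields an inequality that improves itself. A second difficulty is that \eqref{H} concerns typical integers, while the table may be dominated by atypical ones. Lemma \ref{stable} transfers the hypothesis.

\subsubsection*{Upper bounds}
Chebyshev's identity $\log n=\sum_{d\mid n}\Lambda(d)$, applied in all $k$ coordinates at once, reduces the problem to a logarithmically weighted sum. We bound this sum in two ways, using Theorem \ref{repulsion} and convex duality respectively.

Several ideas come from earlier work. The passage to a logarithmically weighted sum, and the use of the largest prime at which two factorizations differ, are from \cite{F}. The use of low moments for $k\ge3$ is from \cite{K1}. Flags and entropy conditions appear in the work of Ford, Green and Koukoulopoulos \cite{FGK} on equal subset sums. Repulsion from a linear barrier was made explicit in this context by Schlitt \cite{S}. The exponent $1/3$ is familiar for walks constrained by a curved obstacle; see \cite{OV}.

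\subsection*{Notation}
Implied constants may depend on $k,K,\eta$. We write $(n)_d:=n(n-1)\cdots(n-d+1)$. The \emph{type} of a prime is $I(p):=\{i:p\in Q_i\}$, and $x_p:=\sum_ix_{p,i}$.

Let $m$ be composed of primes in $\bigcup_iQ_i$. Its \emph{factors} are its prime factors, listed with multiplicity and treated as distinct objects. A \emph{colouring} $a$ of $m$ gives each factor $p$ a colour $a(p)\in I(p)$, and $a_i$ denotes the product of the factors of colour $i$. Two colourings $a,a'$ are \emph{$\pi$-equivalent} if $a(p)$ and $a'(p)$ lie in the same block of $\pi(p)$ for every factor $p$. Let $B_\pi(p,i)$ be the block of $\pi(p)$ containing $i$. Given an intensity $x$, put
\[
w(a):=\prod_px_{p,a(p)},\qquad w_\pi(a):=\prod_px_{p,B_\pi(p,a(p))},
\]
the products being over the factors of $m$. Then $w_\pi(a)$ is the sum of $w(a')$ over the $\pi$-equivalence class of $a$.

The \emph{jumps} of $\pi$ are the numbers $j_l:=\max\{j:k-\#\pi_j\ge l\}$ for $1\le l\le k-\#\pi_1$. We have $e^{|\pi|}=\prod_l\rho^{j_l}$. There is a forest on $\{1,\dots,k\}$, with edges labelled by the jumps, such that the edges with labels at least $j$ have the blocks of $\pi_j$ as their components. There are $O(1)$ flags with given jumps, and $O(L^{k-1})$ flags in all. An index of symbols appears at the end of the paper.

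\section{Useful Lemmas}

Let $\sigma$ be the measure consisting of a mass $\log p$ at each prime power $p^\nu$, together with $du/u$ on $[1,\infty)$.

\begin{lemma}\label{primes}
For $t\ge1$, $j\ge1$, $s>1$ and real $u$, we have $\sigma([0,t])\ll t$ and
\[
\sum_{p\le t}\frac{\log p}p\ll\log t,\qquad\sum_p\frac1{p^s}\ll_s1,\qquad\sum_{p\in D_j}\frac1p\ll1,\qquad\sum_{\substack{p\in D_j\\u\le\log p\le u+1}}\frac1p\ll\rho^{-j}.
\]
\end{lemma}

\begin{proof}
These follow from \eqref{cheb}, partial summation, and the fact that $\log p\asymp\rho^j$ on $D_j$.
\end{proof}

The next lemma is standard; compare \cite[Chapter 0]{HT}.

\begin{lemma}\label{size}
Let $Q$ be any set of primes, $t\ge1$, and $Z=\exp(\sum_{p\in Q,\,p\le t}1/p)$.
\begin{enumerate}[label=(\roman*)]
\item We have $|\S_Q(t)|\ll tZ/(1+\log t)$.
\item If $\sum_{p\in Q,\,p\le u}\log p\ge cu$ for $\sqrt t\le u\le t$, then $|\S_Q(t)|\gg_cU_Q(t)$.
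\end{enumerate}
\end{lemma}

\begin{proof}
Let $m$ run over $\S_Q(t)$. Summing $\log t=\sum_{d\mid n}\Lambda(d)+\log(t/n)$ over $n\in\S_Q(t)$ gives
\[
|\S_Q(t)|\log t\le\sum_m\sigma([0,t/m])\ll t\sum_m1/m\ll tZ.
\]
Also $|\S_Q(t)|\le t\sum_m1/m$, and (i) follows.

In (ii), the same identity gives $|\S_Q(t)|\log t\ge ct\sum_{m\le\sqrt t}1/m$. Give the weight $1/n$ to each integer $n$ composed of primes in $Q\cap[1,t^\epsilon]$. The total weight is $\gg_\epsilon Z$, and the weighted mean of $\log n$ is $O(\epsilon\log t)$. For a small fixed $\epsilon$, half of the weight therefore lies on $n\le\sqrt t$.
\end{proof}

\begin{lemma}[Mecke's formula]\label{mecke}
If $X$ is Poisson with mean $\mu$ and $A\ge0$, then $\E[(X)_dA(X)]=\mu^d\,\E A(X+d)$. If $\omega$ is a Poisson process of rate $1$ and $J$ is an interval of length $\ell$, then for measurable $A\ge0$
\[
\E[(\omega(J))_d\,A(\omega)]=\ell^d\,\E A(\omega+\upsilon),
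\]
where $\upsilon$ consists of $d$ independent uniform points of $J$, independent of $\omega$.
\end{lemma}

\begin{proof}
The first identity is a shift of the summation index. The second follows from it on conditioning on $\omega(J)$.
\end{proof}

\begin{lemma}\label{smooth}
For each $D\ge1$ there is a real random variable $\zeta$ with the following property. For every $\gamma>0$ there are $n\ge1$ and $\theta>0$, depending only on $D$ and $\gamma$, such that the following holds. Let $T\ge1$, and let $\xi_1,\dots,\xi_n\in[0,T]$ be i.i.d., independent of $\zeta$, with $\P(u\le\xi_1\le u+1)\le D/T$ for all $u$. Then a shift by any $b$ with $|b|\le\theta T$ changes the law of $\xi_1+\dots+\xi_n+\zeta$ by at most $\gamma$ in total variation.
\end{lemma}

\begin{proof}
Put $\alpha=1/(18D)$, and let $\zeta$ have the Fej\'er density whose characteristic function is supported on $[-\alpha,\alpha]$.

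Let $1/T\le|t|\le\alpha$. The set of $u\in[0,T]$ for which $tu$ is within $\alpha$ of a given angle is covered by at most $3|t|T$ intervals of length $2\alpha/|t|$. So $\xi_1$ lies in this set with probability at most $3D(2\alpha+|t|)\le1/2$. Hence $|\E e^{it\xi_1}|\le\kappa:=(1+\cos\alpha)/2<1$.

The density of $\xi_1+\zeta$ is $O_D(1/T)$, so the square of its $L^2$ norm is $O_D(1/T)$. Let $h$ be the density of the full sum, and let $\theta\le1$. Plancherel's theorem gives
\[
\|h-h(\cdot-b)\|_2^2\ll_D\int_{|t|\le1/T}t^2b^2\,dt+\frac{\kappa^{2n}}T\ll\frac{\theta^2+\kappa^{2n}}T.
\]
Apply Cauchy--Schwarz on $[-(n+1)T,(2n+1)T]$. This gives
\[
\|h-h(\cdot-b)\|_1\ll_D\sqrt n\,(\theta+\kappa^n)+\P(|\zeta|>n).
\]
Choose $n$ large and then $\theta$ small.
\end{proof}

We next locate the last scale at which $Q_i$ is dense. Put $\varepsilon:=(\log\rho)/(2k)$, and let $t_i\ge0$ be an integer maximizing $\sum_{1\le j\le t_i}(\lambda_j(Q_i)-\varepsilon)$. Then
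\begin{align}
\sum_{t_i<j\le t}\lambda_j(Q_i)&\le\varepsilon(t-t_i)\qquad(t\ge t_i),\label{sparse}\\
\sum_{t<j\le t_i}\lambda_j(Q_i)&\ge\varepsilon(t_i-t)\qquad(0\le t\le t_i).\label{dense}
\end{align}
Call an intensity \emph{regular} if $x_{p,i}\le1$ always, and $x_{p,i}$ depends only on $i$ and on the scale and type of $p$.

\begin{lemma}\label{saddle}
There are a regular intensity $x$ with $\min_\pi\Psi(x,\pi)=\Gamma$, and a random flag $\pi$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\E\log x_{p,B_\pi(p,i)}\ge0$ whenever $p\in Q_i$;
\item $\Gamma=\E|\pi|+\sum_px_p/p$;
\item $x_{p,i}=1$ if $I(p)=\{i\}$, or if $p\in Q_i$ has scale greater than $t_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $f$ is concave, and it decreases on $[1,\infty)$. So no $\Psi(x,\pi)$ decreases if we truncate the $x_{p,i}$ at $1$, or average them with weights $1/p$ over the primes of a given scale and type. By compactness, $\Gamma$ is attained at a regular $x$.

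By the minimax theorem there is a random flag with $\E\Psi(x',\pi)\le\Gamma$ for all intensities $x'$ with entries at most $2$. Thus $x$ maximizes $\E\Psi(\cdot,\pi)$ among these, and $\Psi(x,\pi)=\Gamma$ almost surely. Since $f'(t)=-\log t$, varying $x_{p,i}$ gives (i), with equality if $x_{p,i}>0$. Multiplying by $x_{p,i}$ and summing over $i$ gives $\E\sum_{B\in\pi(p)}x_{p,B}\log x_{p,B}=0$. This proves (ii).

Suppose that, for a flag of positive probability, $\{i\}$ fails to be a block of $\pi_t$ for some $t>t_i$. Take the largest such $t$, and split $i$ off from its block in $\pi_j$ for $t_i<j\le t$. The result is a flag, and $|\pi|$ has fallen by $(t-t_i)\log\rho$. We have $f(u)+f(v)-f(u+v)\le(u+v)\log2$. So, by \eqref{sparse}, the sum over primes has risen by at most $k\varepsilon(t-t_i)\log2$. This is smaller, which contradicts the minimality of $\Psi(x,\pi)$.

In both cases of (iii) we therefore have $x_{p,B_\pi(p,i)}=x_{p,i}$ almost surely. Now (i) forces $x_{p,i}=1$.
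\end{proof}

\section{The Lower Bounds in Proposition \ref{LB}}

Let $x$ be a regular intensity. Let each prime $p$ occur a Poisson number of times with mean $x_p/p$, and give each occurrence the colour $i$ with probability $x_{p,i}/x_p$. All these choices are independent. This defines a random integer $m$ with a colouring $a$. The numbers $\nu_{p,i}$ of occurrences of $p$ with colour $i$ are independent Poisson variables with means $x_{p,i}/p$.

Define
\[
g_i(u):=\frac{e^u}{N_i}\sum_{q\in Q_i,\ q\le N_ie^{-u}}\log q\in[0,K].
\]
For $0<c<1$, call a colouring $a$ of $m$ \emph{$c$-good} if, for every $i$,
\begin{equation}\label{good}
g_i(\log a_i)\ge c\qquad\text{and}\qquad\sum_{p\mid m,\ p\le N_i}\log p\le c^{-1}\log N_i.
\end{equation}
Call two colourings of $m$ \emph{close} if $|\log(a_i/a_i')|\le\log(2K/c)$ for every $i$. Put
\[
R=R(a):=\sum_{a'\text{ close to }a}w(a').
\]
The next three lemmas are proved in Section \ref{LBproofs}.

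\begin{lemma}\label{reduce}
We have $|\S_1\cdots\S_k|\gg_cF\exp\big(\sum_px_p/p\big)\,\E[\mathbf1_{c\text{-good}}/R]$.
\end{lemma}

\begin{lemma}\label{stable}
Assume \eqref{H} for each $i$. There are an integer $J\ge1$ and $c>0$, depending only on $k,K,\eta$, with the following property. Put $s_i:=\max(t_i-J,0)$, and suppose that $x_{p,i}=1$ whenever $p\in Q_i$ has scale greater than $s_i$. Let $\varphi>0$ be a non-increasing function of those $\nu_{p,i}$ for which $p$ has scale at most $s_i$. Then $\E[\varphi\mathbf1_{c\text{-good}}]\gg\E\varphi$.
\end{lemma}

From now on $J$ and $c$ are as in Lemma \ref{stable}. Let $\lambda_{j,I}$ be the reciprocal sum of the primes of scale $j$ and type $I$. Let $X_{j,I}$ be the number of factors of $m$ of this scale and type, and put
\[
Z_j:=\sum_{|I|\ge2,\ \lambda_{j,I}>0}X_{j,I}/\lambda_{j,I}.
\]
Let $\mathcal C$ be the $\sigma$-field generated by the numbers of factors of each scale, type and colour. Both $Z_j$ and $w_\pi(a)$ are $\mathcal C$-measurable.

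\begin{lemma}\label{collide}
We have $\E[R\mid\mathcal C]\ll\sum_\pi e^{-|\pi|}w_\pi(a)\prod_lZ_{j_l}$, where the $j_l$ are the jumps of $\pi$.
\end{lemma}

\subsection*{The lower bound under \eqref{sun}}
Take $x_{p,i}=1$ for all $p\in Q_i$, so that $F\exp(\sum_px_p/p)=U_1\cdots U_k$. Let $X_j$ be the number of factors of $m$ in $Q\cap D_j$. These variables realize the walk \eqref{walk}. Let $\P^*$ be the probability measure with density $k^{-M}/\Phi_k(Q)$. By Lemma \ref{reduce} it suffices to show that
\begin{equation}\label{goal}
\P^*(c\text{-good})\gg1,\qquad\P^*(R>Ak^M)\to0\ \text{ uniformly as }A\to\infty.
\end{equation}

For the first claim put $s=\min_is_i$, $M_0=\max_{j\le s}W_j$ and $M_1=\max_{j\ge s}(W_j-W_s)$. Then $M_0\le M\le M_0+M_1$, and $M_1$ is independent of $M_0$. By \eqref{sparse} and $k\varepsilon\le1/2$, we have $\mu_{s+1}+\dots+\mu_j\le(j-s)/2+O(1)$. Hence
\[
\E(3/2)^{M_1}\le\sum_{j\ge s}\E(3/2)^{W_j-W_s}\ll\sum_{n\ge0}e^{(1/4-\log(3/2))n}\ll1.
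\]
Apply Lemma \ref{stable} with $\varphi=k^{-M_0}$. For a large constant $A$ we obtain
\[
\E[k^{-M}\mathbf1_{c\text{-good}}]\ge k^{-A}\big(\E[\varphi\mathbf1_{c\text{-good}}]-\P(M_1>A)\,\E\varphi\big)\gg\E\varphi\ge\Phi_k(Q).
\]

For the second claim, choose $\beta=\beta(k)\in(0,1]$ so that every partition $P$ of $\{1,\dots,k\}$ satisfies
\begin{equation}\label{beta}
\frac1k\sum_{B\in P}|B|^{1+\beta}\le\rho^{\beta(k-\#P)}.
\end{equation}
This is possible for the following reason. The two trivial partitions give equality for all $\beta$. For any other $P$ there is equality at $\beta=0$, and the left side has the smaller derivative there, because $b\log b/(b-1)$ is strictly increasing for $b>1$.

Let $\mathcal X\subseteq\mathcal C$ be generated by the $X_{j,I}$, and let $Y$ count the factors with $2\le|I(p)|<k$. Given $\mathcal X$, the factors in $Q$ have independent uniform colours. So \eqref{beta} gives
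\[
\E\big[(e^{-|\pi|}w_\pi(a))^\beta\mid\mathcal X\big]\le k^{\beta Y}\prod_j\rho^{\beta(k-\#\pi_j)(X_j-1)}=k^{\beta Y}\prod_l\rho^{\beta W_{j_l}}.
\]
Now use Jensen's inequality, Lemma \ref{collide} and the subadditivity of $t^\beta$. A flag has at most $k-1$ jumps, $M\ge0$ and $\rho^{k-1}=k$. Therefore
\[
\E[R^\beta\mid\mathcal X]\ll k^{\beta(Y+M)}(1+\Xi)^{k-1},\qquad\Xi:=\sum_{1\le j\le L}(1+Z_j)\rho^{-\beta(M-W_j)}.
\]
The density of $\P^*$ is $\mathcal X$-measurable, so the same bound holds under $\P^*$.

Since $Y$ is independent of the walk, \eqref{sun} gives $\E^*Y\le kK$. Adding one factor does not increase $k^{-M}$, and it changes $M-W_j$ by at most $1$. Thus Lemma \ref{mecke} and Theorem \ref{repulsion} give
\[
\E^*\Xi\ll\E^*\sum_j\rho^{-\beta(M-W_j)}\ll\sum_{h\ge0}(h+1)^{14}\rho^{-\beta h}\ll1.
\]
Markov's inequality, applied to $Y$, to $\Xi$, and conditionally to $R^\beta$, completes the proof of \eqref{goal}.

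\subsection*{The general lower bound}
Take $x$ from Lemma \ref{saddle}, and reset $x_{p,i}$ to $1$ for the $p\in Q_i$ with scale in $(s_i,t_i]$. These primes have bounded reciprocal sum. So $x$ is still regular, and $\Psi(x,\pi)\ge\Gamma-O(1)$ for all $\pi$. Lemma \ref{stable} with $\varphi=1$ gives $\P(c\text{-good})\gg1$.

For a partition $P$ and $j\le L$, put
\[
Y_P(j):=\sum_{p\in D_1\cup\dots\cup D_j}\ \sum_{B\in P}\ \sum_{i\in B}\nu_{p,i}\log x_{p,B},
\]
omitting the terms with $x_{p,B}=0$. This process has independent increments. A prime $p$ contributes $p^{-1}\sum_Bx_{p,B}\log x_{p,B}$ to its mean, and $p^{-1}\sum_Bx_{p,B}\log^2x_{p,B}\ll1/p$ to its variance.

Let $A\ge1$. By the inequalities of Kolmogorov and Markov, outside an event of probability $O(1/A)$ all of the following hold:
\[
|Y_P(j)-\E Y_P(j)|\le A\sqrt L\ \text{ for all }P,j,\qquad\sum_jZ_j\le AL,\qquad R\le A\,\E[R\mid\mathcal C].
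\]
A flag is constant on each of at most $k$ intervals of scales. Factors of scale greater than $L$ do not affect $w_\pi(a)$, by Lemma \ref{saddle}(iii). Hence, for every $\pi$,
\[
\log w_\pi(a)-|\pi|\le\sum_p\frac{x_p}p-\Psi(x,\pi)+2kA\sqrt L.
\]
Take $A$ to be a large constant and use Lemma \ref{collide}. With probability $\gg1$, the colouring is $c$-good and $R\le\exp(\sum_px_p/p-\Gamma+O(\sqrt L))$. Lemma \ref{reduce} now completes the proof of Proposition \ref{LB}.

\section{The Upper Bounds in Proposition \ref{UB}}

The \emph{cell} of a colouring is the vector $(\lfloor\log a_i\rfloor)_{i\le k}$. Let $V(m)$ be the number of distinct cells of colourings of $m$. This is a discrete form of Ford's function $L(a)$ and of its analogue in \cite{K1}. The next two lemmas are proved in Section \ref{UBproofs}.

\begin{lemma}\label{Vprops}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item We have $V(mm')\le2^kV(m)V(m')$ and $V(m)\ll(1+\log m)^{k-1}$.
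\item Let $\Omega_L(m)$ count the factors of $m$ of scale at most $L$. The colourings in one $\pi$-equivalence class have $O\big((1+\Omega_L(m))^{k-1}e^{|\pi|}\big)$ distinct cells.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{UBreduce}
We have $|\S_1\cdots\S_k|\ll F\sum_mV(m)/m$, where $m$ runs over the squarefree integers composed of primes in $\bigcup_iQ_i$.
\end{lemma}

\subsection*{The bound by $\Phi_k$}
For squarefree $m$ we have $V(m)\le\prod_{p\mid m}|I(p)|$. Use this and Lemma \ref{Vprops}(i) to remove the primes outside $Q$ from the sum in Lemma \ref{UBreduce}. Now let $m$ be the random integer in which each $p\in Q$ occurs a Poisson number of times with mean $k/p$. A squarefree value $m$ has probability $k^{\Omega(m)}m^{-1}\exp(-k\sum_{p\in Q}1/p)$, where $\Omega(m)$ is the number of factors. Therefore
\[
|\S_1\cdots\S_k|\ll U_1\cdots U_k\,\E\big[V(m)k^{-\Omega(m)}\big].
\]

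Let $X_j$ count the factors of scale $j$. For any $j\ge0$, split $m$ into its factors of scale at most $j$ and the rest. Lemma \ref{Vprops}(i) and H\"older's inequality give
\[
V(m)k^{-\Omega(m)}\ll k^{-W_j}\Big(1+\sum_{i\le j}\rho^{i-j}X_i\Big)^{k-1}\ll k^{-W_j}\Big(1+\sum_{i\le j}\rho^{i-j}(X_i)_{k-1}\Big).
\]
Put $T_h:=\{j\ge0:W_j\ge M-h\}$. We bound the left side by the sum of the right side over $j\in T_0$.

If $j\in T_0$ after $X_i$ has been increased by $k-1$, then $j\in T_{k-1}$ beforehand. So Lemma \ref{mecke} gives
\[
\E[(X_i)_{k-1}k^{-M}\mathbf1_{j\in T_0}]\ll\E[k^{-M}\mathbf1_{j\in T_{k-1}}].
\]
Summing over $i$ and $j$ and applying Theorem \ref{repulsion}, we obtain
\[
\E\big[V(m)k^{-\Omega(m)}\big]\ll\E\big[k^{-M}|T_{k-1}|\big]\ll\Phi_k(Q).
\]

\subsection*{The bound by $\Gamma$}
Take $x$ and the random flag from Lemma \ref{saddle}, and write $\Gamma_0=\E|\pi|$. Let $m$ be squarefree. By part (i) of that lemma, every colouring $a$ satisfies $\E[\log w_\pi(a)-|\pi|]\ge-\Gamma_0$. So for some flag $\pi$ we have
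\[
e^{|\pi|}\le e^{\Gamma_0}w_\pi(a).
\]
Cover the colourings of $m$ by the $\pi$-equivalence classes that satisfy this inequality, as $\pi$ varies. For a fixed $\pi$, the values of $w_\pi$ on all the classes add up to $\prod_{p\mid m}x_p$. Lemma \ref{Vprops}(ii) therefore gives
\[
V(m)\ll L^{k-1}(1+\Omega_L(m))^{k-1}e^{\Gamma_0}\prod_{p\mid m}x_p.
\]
Divide by $m$ and sum. With $X$ a Poisson variable of mean $O(L)$, we obtain
\[
\sum_m\frac{V(m)}m\ll L^{k-1}\exp\Big(\Gamma_0+\sum_p\frac{x_p}p\Big)\E(1+X)^{k-1}\ll L^{2k-2}e^\Gamma,
\]
by Lemma \ref{saddle}(ii). Together with Lemma \ref{UBreduce}, this proves Proposition \ref{UB}.

\section{Proof of the Corollaries: Phase Transitions for a Poisson Walk}

For a finitely supported sequence of means $\mu$, write $\Phi(\mu)=\E k^{-M}$ and $v_j=\mu_1+\dots+\mu_j$. We realize the walk as $W_j=\Pi(v_j)-j$, where $\Pi$ is a Poisson counting process of rate $1$.

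\begin{lemma}\label{perturb}
If $C\ge0$ and $v_j\le v_j'+C$ for all $j$, then $\Phi(\mu)\ge e^{-C}\Phi(\mu')$.
\end{lemma}

\begin{proof}
We have $W_j\le\Pi(v_j'+C)-j$. The event $\Pi(C)=0$ has probability $e^{-C}$. Conditionally on it, the right side is the walk attached to $\mu'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{concave}]
By Theorem \ref{main}, $r_k(N)\asymp\Phi(\mu)$. Let $\alpha_j$ attain the maximum defining $G(\hat\mu_j)$, and put $\alpha_0=1$ and $\alpha_{L+1}=0$. The $\alpha_j$ are non-increasing. They are constant on each maximal linear piece of the majorant, and on such a piece $\mu$ and $\hat\mu$ have the same sum. Hence
\begin{equation}\label{Delta}
\Delta:=\sum_{j\le L}G(\hat\mu_j)=\sum_{j\le L}\big(\mu_j(1-k^{-\alpha_j})-\alpha_j\log k\big).
\end{equation}
By partial summation, no other non-increasing sequence in $[0,1]$ makes the right side larger. Put
\[
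\overline W:=\sum_{j=1}^L\alpha_j(X_j-1)=\sum_{j=0}^L(\alpha_j-\alpha_{j+1})W_j\le M.
\]
Then $\Phi(\mu)\le\E k^{-\overline W}=e^{-\Delta}$.

In the other direction, Lemma \ref{perturb} and a change of measure give
\begin{equation}\label{tilt}
\Phi(\mu)\ge\Phi(\hat\mu)=e^{-\Delta}\,\widetilde\E\,k^{-(M-\overline W)},
\end{equation}
where under $\widetilde\E$ the means are $\hat\mu_jk^{-\alpha_j}$. Let $j'$ be the last index with $\alpha_{j'}=1$, and $j''$ the last with $\alpha_{j''}>0$. The new means are at least $1$ up to $j'$, equal to $1$ on $(j',j'']$, and at most $1$ afterwards. So we may couple with a walk $W'$ whose means are all $1$, in such a way that
\[
W_j-W_{j'}\le W'_j-W'_{j'}\quad(0\le j\le L),
\]
with equality for $j'\le j\le j''$. Since $\overline W$ is an average of $W_{j'},\dots,W_{j''}$, we get $M-\overline W\le2\max_{j\le L}|W'_j|$. Mogul'skii's small deviation theorem \cite{Mo} gives $\P(\max_{j\le L}|W_j'|\le L^{1/3})\ge e^{-O(L^{1/3})}$. The stated estimate follows.

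To see that it is sharp, fix $c_0\in(0,1/2)$ with $k^{2c_0}\delta_k<1$. Take $\alpha_j=c_0(2-j/L)$ and $\mu_j=k^{\alpha_j}$ for $1\le j\le L$. Let $N=\exp(\rho^L)$, and let $Q$ contain an evenly spaced proportion $\delta_k\mu_j$ of the rational primes of each scale $j\le L$. Then \eqref{H} holds by Lemma \ref{size}(ii). By Mertens' theorem, the cumulative means of $Q$ are $v_j+O(1)$. This error changes $\log\Phi$ and $\Delta$ by $O(1)$, by Lemma \ref{perturb} and the maximality in \eqref{Delta}.

For the sequence $\mu$ there is equality in \eqref{tilt}, all the new means are $1$, and
\[
M-\overline W\ge\frac{c_0}L\sum_{j=1}^L(M-W_j).
\]
Take $\asymp L^{1/3}$ disjoint intervals $\mathcal I\subseteq[1,L]$ of length $\lceil L^{2/3}\rceil$. The sums $\sum_{j\in\mathcal I}(\max_{\mathcal I}W-W_j)$ are independent. By Donsker's theorem, each exceeds $L$ with probability $\gg1$. Hence $\Phi(\mu)\le\exp(-\Delta-c_1L^{1/3})$ for some $c_1>0$.
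\end{proof}

\begin{proof}[Proof of Corollary \ref{test}]
We have $r_k(N)\asymp\Phi_k(Q\cap[1,N])$, which decreases to $\Phi_k(Q)$. The event $M<\infty$ is a tail event, so it has probability $0$ or $1$. This proves the first assertion.

For the second, put $\psi_j=\psi(j\log\rho)$, so that $v_j=j-\psi_j\sqrt j+O(1)$. By the strong approximation theorem \cite{KMT}, we may assume that almost surely $\Pi(t)=t+B(t)+O(\log t)$, where $B$ is a standard Brownian motion. Since $v_j-j\ll\sqrt j\log j$, the Borel--Cantelli lemma shows that almost surely
\[
W_j=B(t)-\psi_j\sqrt j+O(j^{1/3})\qquad(j\le t<j+1).
\]

Kolmogorov's test \cite{IM} concerns a positive non-decreasing function $\chi$. It states that $B(t)>\chi(t)\sqrt t$ holds for arbitrarily large $t$ with probability $0$ or $1$, according as $\int^\infty\chi e^{-\chi^2/2}dt/t$ converges or diverges.

If our integral converges, apply the test with $\chi(t)=\psi_j-1/\psi_j$, where $j=\lfloor t\rfloor$. If it diverges, use $\chi(t)=\psi_j+1/\psi_j$. These changes do not affect convergence. Since $\sqrt j/\psi_j\gg\sqrt j/\log j$, we get $W_j\to-\infty$ in the first case and $M=\infty$ in the second.
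\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
By Lemma \ref{perturb} we may take $\mu_j=\mu:=\delta/\delta_k$ for all $j\le L$. Note that $\mu<k$. For the walk with all means equal to $\mu$, put $\phi_L=\E k^{-\max_{j\le L}W_j}$, so that $r_k(N)\asymp\phi_L$. If $\mu<1$, the law of large numbers gives $\phi_L\gg1$.

In the other cases we use Spitzer's identity \cite{Sp}:
\[
\sum_{L\ge0}\phi_Lz^L=\exp\Big(\sum_{n\ge1}\frac{b_n}nz^n\Big),\qquad b_n:=\E k^{-\max(W_n,0)}.
\]
If $\mu=1$, then $b_n=1/2+O(n^{-1/2})$. So the series is asymptotic to a positive constant times $(1-z)^{-1/2}$ as $z\uparrow1$. Since $\phi_L$ is monotone, Karamata's Tauberian theorem gives $\phi_L\asymp L^{-1/2}$.

If $1<\mu<k$, change the means to $1$ and use Stirling's formula. This gives
\[
b_n=e^{-nG(\mu)}\,\widetilde\E\big[\mu^{W_n}k^{-\max(W_n,0)}\big]\asymp e^{-nG(\mu)}n^{-1/2}.
\]
So $e^{LG(\mu)}\phi_L$ is the coefficient of $z^L$ in $\exp(\sum b_n'z^n)$, where $b'_n\asymp n^{-3/2}$. This coefficient is at least $b_L'$. Every composition of $L$ into $r$ parts has a part of size at least $L/r$, so the coefficient is also
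\[
\ll\sum_{r\ge1}\frac r{r!}\Big(\frac Lr\Big)^{-3/2}\Big(\sum_nb_n'\Big)^{r-1}\ll L^{-3/2}.
\]
Finally, $L=k\delta_k\log\log N+O(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{div}]
Let $E$ be the right side of the claimed estimate, and put $A(u,v)=|\S_Q(u)\cdot\S_Q(v)|$. By Theorem \ref{main} and Lemma \ref{perturb},
\[
A(u,v)\asymp(u/y)E\qquad(\sqrt y\le u\le2y,\quad x/(2y)\le v\le x/y).
\]
The upper bound follows from $H_Q(x,y,2y)\le A(2y,x/y)$.

The set $Q$ contains two primes, and their logarithms have an irrational ratio. So there is $C\ge1$ such that, for every $t\ge C$, the interval $[t,\sqrt2t]$ contains an integer composed of primes in $Q$. Put $u=y/C$ and $v=x/(2y)$. For a small constant $\kappa$ we have $A(\kappa u,v)\le A(u,v)/2$. By the pigeonhole principle, there is $z\le u$ such that $\gg E$ integers have the form $ab$ with $a\in\S_Q(u)\cap(z,\sqrt2z]$ and $b\in\S_Q(v)$. Multiply these by a fixed integer in $[y/z,\sqrt2y/z]$ composed of primes in $Q$. All the resulting integers are counted by $H_Q(x,y,2y)$.
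\end{proof}

\section{Repulsion from an Arbitrary Barrier}

This section uses nothing from the rest of the paper except Lemma \ref{mecke}.

\begin{theorem}\label{repulsion}
Let $\kappa\ge1$, and let $\mu_1,\mu_2,\ldots\in[0,\kappa]$, with only finitely many non-zero. Define $W_j$ and $M$ by \eqref{walk}, and put $T_h:=\{j\ge0:W_j\ge M-h\}$. Then for every non-increasing function $\varphi\ge0$ and every integer $h\ge0$,
\[
\E\big[\varphi(M)\,|T_h|\big]\ll_\kappa(h+1)^{14}\,\E\varphi(M).
\]
\end{theorem}

\begin{remark}
The choice $\varphi(M)=\mathbf1_{M\le u}$ conditions a Poisson process to obey the barrier $\Pi(v_j)\le j+u$ for all $j$. The bound is uniform in the barrier, however improbable the conditioning. We have not tried to optimize the exponent $14$.
\end{remark}

\begin{proof}
We may assume that $\varphi(0)>0$. Let $\E^*$ denote expectation with density $\varphi(M)/\E\varphi(M)$. Put $\tau(h)=\E^*|T_h|\ge1$ and $d=h+1$. We shall prove that
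\begin{equation}\label{rec}
\tau(h)\le Cd^7\sqrt{\tau(2h+1)}+2^{-d}\tau(2h+1),
\end{equation}
where $C$ depends only on $\kappa$.

This suffices. If $\mu_j=0$ for $j>j_0$, then $|T_h|\le j_0+d$. So $\Theta:=\sup_{d\ge15}\tau(d-1)/d^{14}$ is finite. By \eqref{rec} we have $\Theta\le2^7C\sqrt\Theta+\Theta/2$, whence $\Theta\le2^{16}C^2$. Smaller values of $h$ are covered by monotonicity.

Let $\omega$ be a Poisson process of rate $1$ on $\mathbb R$, and write $W_j=\omega((0,v_j])-j$ with $v_j=\mu_1+\dots+\mu_j$. Put
\[
\ell:=2\kappa d^2,\qquad J_j:=(v_j-\ell,v_j],\qquad n_j:=\omega(J_j).
\]
We need two deterministic facts:
\begin{gather}
\#\{i\in T_h:v_i\in J_j\}\le d(n_j+1),\label{few}\\
n_j\ge2d^2-h\qquad\text{if }j\in T_h\text{ and }v_j\ge\ell.\label{many}
\end{gather}
For \eqref{few}, the number $\omega((0,v_i])$ takes at most $n_j+1$ values, and each value allows at most $d$ indices $i\in T_h$. For \eqref{many}, put $i=j-2d^2$. Then $i\ge0$, $v_i\ge v_j-\ell$, and $W_i\le M\le W_j+h$.

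Call $j\in T_h$ \emph{heavy} if $n_j>4\ell$, and \emph{light} otherwise. Let $\upsilon_j$ denote $d$ independent uniform points of $J_j$.

\medskip\noindent\emph{Step 1: heavy indices.}
If $j$ is heavy, then $(n_j)_d\ge(2\ell)^d$. Adding $\upsilon_j$ to $\omega$ does not increase $\varphi(M)$, and $T_h(\omega+\upsilon_j)\subseteq T_{2h+1}(\omega)$. So Lemma \ref{mecke} gives
\[
\E[\varphi(M)\mathbf1_{j\text{ heavy}}]\le2^{-d}\,\E[\varphi(M)\mathbf1_{j\in T_{2h+1}}].
\]
The heavy indices therefore contribute at most $2^{-d}\tau(2h+1)$ to $\tau(h)$.

\medskip\noindent\emph{Step 2: light indices produce many pairs.}
Call a pair $j<j'$ \emph{matched} if
\begin{itemize}
\item $j,j'\in T_h$ and $\ell\le v_j\le v_{j'}-\ell$;
\item $n_j=n_{j'}\le4\ell$;
\item some $j^*\in T_0$ has $v_{j^*}\notin(v_j-\ell,v_{j'}]$.
\end{itemize}
Let $\mathcal N$ be the number of light indices, and $\mathcal P$ the number of matched pairs.

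Select the largest light index $j$, discard the other light indices $i$ with $v_i\in J_j$, and repeat. By \eqref{few}, this selects at least $\mathcal N/(5d\ell)$ indices. Their intervals $J_j$ are disjoint.

Fix $j^*\in T_0$. At most one selected index has $v_j<\ell$, and at most one has $v_{j^*}\in J_j$. Remove these. Sort the rest into at most $8\ell$ classes, according to the value of $n_j$ and the side of $v_{j^*}$ on which $J_j$ lies. Any two indices in the same class are matched, so each class has at most $1+\sqrt{2\mathcal P}$ members. Hence
\begin{equation}\label{pairs}
\mathcal N\ll_\kappa d^5(1+\sqrt{\mathcal P}).
\end{equation}

\medskip\noindent\emph{Step 3: moving points.}
Fix $j<j'$ with $\ell\le v_j\le v_{j'}-\ell$. Let $E_{j,j'}$ be the event that
\begin{itemize}
\item $j\in T_{2h+1}$, $j'\in T_h$ and $d\le n_{j'}\le5\ell$;
\item no $i\in T_h$ has $v_j\le v_i\le v_{j'}-\ell$.
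\end{itemize}
Suppose that $(j,j')$ is matched for $\omega+\upsilon_j$, and compare this configuration with $\omega+\upsilon_{j'}$. Moving the $d$ points to the right increases no $W_i$. It leaves $W_i$ unchanged if $v_i\le v_j-\ell$ or $v_i\ge v_{j'}$. It lowers $W_i$ by exactly $d$ if $v_j\le v_i\le v_{j'}-\ell$. So $M$ is unchanged, and $\omega+\upsilon_{j'}\in E_{j,j'}$.

Let $n$ be the common value of $n_j$ and $n_{j'}$ before the move. After the move $n_{j'}=n+d$, and \eqref{many} gives
\[
\frac{(n+d)_d}{(n)_d}\le\Big(1+\frac d{n-h}\Big)^d\le\Big(1+\frac1d\Big)^d\le e.
\]
Put $A=\varphi(M)\mathbf1_{(j,j')\text{ matched}}/(n_j)_d$ and $A'=\varphi(M)\mathbf1_{E_{j,j'}}/(n_{j'})_d$, each being $0$ off its event. We have shown that $A(\omega+\upsilon_j)\le eA'(\omega+\upsilon_{j'})$. Applying Lemma \ref{mecke} to both sides yields
\[
\E[\varphi(M)\mathbf1_{(j,j')\text{ matched}}]\le e\,\E[\varphi(M)\mathbf1_{E_{j,j'}}].
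\]

It remains to count how many of the events $E_{j,j'}$ can occur together. Fix $j\in T_{2h+1}$, and let $j'$ be the largest index, if there is one, for which $E_{j,j'}$ occurs. If $E_{j,j''}$ also occurs, then $j''\in T_h$ and $v_j\le v_{j''}\le v_{j'}$. The last condition in $E_{j,j'}$ forces $v_{j''}\in J_{j'}$. By \eqref{few}, there are at most $d(5\ell+1)$ such $j''$. Summing over all pairs, we find that
\[
\E^*\mathcal P\ll_\kappa d^3\tau(2h+1).
\]
By \eqref{pairs} and Cauchy--Schwarz, $\E^*\mathcal N\ll_\kappa d^7\sqrt{\tau(2h+1)}$. Together with Step 1, this proves \eqref{rec}.
\end{proof}

\section{Proof of Lower Bound Lemmas}\label{LBproofs}

\begin{proof}[Proof of Lemma \ref{reduce}]
For a $c$-good colouring $a$ of $m$ with $w(a)>0$, let
\[
\mathcal B(a):=\Big\{\mathbf q\in Q_1\times\dots\times Q_k:\frac c{2K}\cdot\frac{N_i}{a_i}<q_i\le\frac{N_i}{a_i}\text{ for all }i\Big\}.
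\]
Give $\mathbf q$ the mass $\prod_i\log q_i$. By \eqref{cheb} and \eqref{good}, the set $\mathcal B(a)$ has mass at least $(c/2)^kN_1\cdots N_k/m$.

If $\mathcal B(a)$ meets $\mathcal B(a')$, then $a$ and $a'$ are close. So for each $m$ and $\mathbf q$ we have $\sum_{a:\,\mathbf q\in\mathcal B(a)}w(a)/R(a)\le1$. Let $\mathcal B(m)$ be the union of the $\mathcal B(a)$. The pairs $(m,\mathbf q)$ with $\mathbf q\in\mathcal B(m)$ then have total mass
\[
\gg_cN_1\cdots N_k\sum_m\sum_{\substack{a\ c\text{-good}\\w(a)>0}}\frac{w(a)}{mR(a)}\ge N_1\cdots N_k\exp\Big(\sum_p\frac{x_p}p\Big)\E\Big[\frac{\mathbf1_{c\text{-good}}}R\Big].
\]
The last step holds because the outcome $(m,a)$ has probability
\[
\exp\Big(-\sum_p\frac{x_p}p\Big)\frac{w(a)}m\prod_{p^\nu\|m}\frac1{\nu!}.
\]

Each pair gives an element $n=mq_1\cdots q_k$ of $\S_1\cdots\S_k$. By \eqref{good}, this element satisfies $\sum_{p\mid n,\,p\le N_i}\log p\le(c^{-1}+k)\log N_i$ for every $i$. Since $n$ and $\mathbf q$ determine $m$, the pairs that give a fixed $n$ have total mass $O_c(\prod_i\log N_i)$. The lemma follows.
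\end{proof}

\begin{proof}[Proof of Lemma \ref{stable}]
In the first two steps we fix a colour $i$ and drop it from the notation $Q_i,N_i,U_i,g_i,t_i,s_i$. Let $Y$ be the logarithm of a random integer in which each $p\in Q$ occurs a Poisson number of times with mean $1/p$. Write $Y=Y^-+Y^+$, where $Y^-$ comes from the scales at most $s$.

\medskip\noindent\emph{Step 1: using the hypothesis.}
Every integer is the product of a squarefree integer and a squarefull integer $b$. By Lemma \ref{primes}, $\sum_bb^{-2/3}\ll1$. We also have $1+\log N\le(1+\log b)(1+\log(N/b))$ for $b\le N$. So by Lemma \ref{size}(i), the number of elements of $\S_Q(N)$ with $b>b_0$ is
\[
\ll U\sum_{b>b_0}\frac{1+\log b}b\ll Ub_0^{-1/4}.
\]
Take $b_0$ to be a large constant. Then \eqref{H} shows that $\S_Q(N)$ has $\gg U$ squarefree elements. Only $O(U/\sqrt N)$ of them are at most $\sqrt N$. Summing $\log n=\sum_{q\mid n}\log q$ over them, we get
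\[
U\log N\ll N\sum_{\substack{m\in\S_Q(N)\\m\text{ squarefree}}}\frac{g(\log m)}m\le U\log N\cdot\E g(Y).
\]
Since $g\le K$, there is a constant $c_0\in(0,1)$ such that
\[
\P(Y\in\mathcal G)\ge c_0,\qquad\mathcal G:=\{u:g(u)\ge c_0\}.
\]

\medskip\noindent\emph{Step 2: changing the small primes.}
We claim that for every $A\ge1$ there are $J$ and $c>0$, depending only on $A,k,K,\eta$, such that
\begin{equation}\label{shift}
\P\big(g(Y^++u)\ge c\big)\ge c_0/2\qquad\big(0\le u\le A(\rho^s-1)\big).
\end{equation}
If $s=0$, this is Step 1. So assume that $s=t-J>0$, with $J$ even, and put $\gamma=c_0/10$.

By \eqref{dense} and Lemma \ref{primes}, there are $\gg J$ scales $j\in(t-J/2,t]$ with $\lambda_j(Q)\ge\varepsilon/2$. Given the number of factors in such a scale, their logarithms are i.i.d. They satisfy the hypothesis of Lemma \ref{smooth} with $T=\rho^j$ and a constant $D$. Let $\zeta,n,\theta$ be given by that lemma.

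Each of these scales contains exactly $n$ factors with probability $\gg1$, independently of the others. For large $J$, at least one of them does so with probability at least $1-\gamma$. Conditioning on the numbers of factors, we see that a shift of size at most $\theta\rho^{s+J/2}$ changes the law of $Y^++\zeta$ by at most $2\gamma$ in total variation.

Since $\E Y^-\ll\rho^s$, there is a constant $H\ge1$, independent of $J$, with $\P(Y^->H\rho^s)\le\gamma$ and $\P(|\zeta|>H)\le\gamma$. So some $u_0\in[0,H\rho^s]$ satisfies $\P(Y^++u_0\in\mathcal G)\ge9\gamma$. Therefore
\[
\P\big(Y^++\zeta+u_0\in\mathcal G+[-H,H]\big)\ge8\gamma.
\]
Take $J$ so large that $A+3H\le\theta\rho^{J/2}$. Then we may replace $u_0$ by $u+2H$ at a cost of $2\gamma$. Removing $\zeta$ costs another $\gamma$, and gives
\[
\P\big(Y^++u\in\mathcal G-[0,4H]\big)\ge5\gamma.
\]
By definition, $g(v-h)\ge e^{-h}g(v)$ for $h\ge0$. This proves \eqref{shift} with $c=c_0e^{-4H}$.

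\medskip\noindent\emph{Step 3: all colours together.}
Work under the probability measure with density $\varphi/\E\varphi$. The contributions $Y_i^+$ to $\log a_i$ from the scales above $s_i$ keep their original laws. They remain independent of each other and of the remaining variables.

By Lemma \ref{mecke} and the monotonicity of $\varphi$, every $\nu_{p,i}$ has mean at most $1/p$. So the rest of $\log a_i$ has mean $O(\rho^{s_i}-1)$. For a large $A=A(k,K)$, with probability at least $1/2$ it is at most $A(\rho^{s_i}-1)$ for every $i$. By \eqref{shift}, the first condition in \eqref{good} then holds for all $i$ with probability at least $\frac12(c_0/2)^k$.

This remains true if $c$ is decreased. By Markov's inequality and Lemma \ref{primes}, the second condition in \eqref{good} fails with probability $O(c)$. Taking $c$ small completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{collide}]
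Condition on $\mathcal C$. We may view the factors as a fixed list of labelled objects with known scales, types and colours, arranged in non-increasing order of scale. Their values are independent. Since $x$ is regular, a factor of scale $j$ and type $I$ equals a given prime $p$ of that scale and type with probability $1/(p\lambda_{j,I})$. The possible colourings $a'$ and their weights $w(a')$ do not depend on these values.

Fix $a'$, and build a forest on $\{1,\dots,k\}$ as follows. Go through the list. Whenever $a(p)$ and $a'(p)$ lie in different components, join them by an edge labelled with the scale of $p$, and call $p$ a \emph{pivot}. A pivot has $|I(p)|\ge2$, so its scale is at most $L$. The forest determines a flag $\pi$ whose jumps $j_l$ are the scales of the pivots. By construction, $a'$ is $\pi$-equivalent to $a$.

With $\mathbf e_1,\dots,\mathbf e_k$ the standard basis, we have
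\begin{equation}\label{vector}
(\log a_i'-\log a_i)_{i\le k}=\sum_p(\mathbf e_{a'(p)}-\mathbf e_{a(p)})\log p.
\end{equation}
The vectors attached to the pivots are linearly independent, since they come from a forest. So once the other factors are fixed, closeness confines the logarithm of each pivot to an interval of length $O(1)$. By Lemma \ref{primes},
\[
\P(a'\text{ is close to }a\mid\mathcal C)\ll\prod_l\frac{\rho^{-j_l}}{\lambda_{j_l,I_l}}=e^{-|\pi|}\prod_l\frac1{\lambda_{j_l,I_l}},
\]
where $I_l$ is the type of the $l$-th pivot. The colourings with a given flag and given pivots have total weight at most $w_\pi(a)$. Summing over the pivots, and then over $\pi$, proves the lemma.
\end{proof}

\section{Proof of Upper Bound Lemmas}\label{UBproofs}

\begin{proof}[Proof of Lemma \ref{Vprops}]
A colouring of $mm'$ is a pair of colourings, and its cell is the sum of their cells plus an element of $\{0,1\}^k$. The coordinates of a cell of $m$ are non-negative, and their sum is $\log m+O(1)$. These two facts prove (i).

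For (ii), fix $a$ in the class. Take a labelled forest for $\pi$, and let $\mathbf f_l=\mathbf e_i-\mathbf e_{i'}$, where $\{i,i'\}$ is the edge labelled $j_l$. Let $a'$ be $\pi$-equivalent to $a$, and let $p$ be a factor of scale $j$. Then $\mathbf e_{a'(p)}-\mathbf e_{a(p)}$ is a signed sum of distinct $\mathbf f_l$ with $j_l\ge j$. So the vector \eqref{vector} has the form $\sum_lc_l\mathbf f_l$ with $|c_l|\le\Omega_L(m)\rho^{j_l}$. Any translate of the set of such vectors meets
\[
\ll\prod_l(1+\Omega_L(m)\rho^{j_l})\le(1+\Omega_L(m))^{k-1}e^{|\pi|}
\]
unit cubes of the integer grid.
\end{proof}

\begin{proof}[Proof of Lemma \ref{UBreduce}]
Regard $\sigma$ as a measure on the disjoint union of the prime powers and the half-line $[1,\infty)$. Put $[u]=u$ on the first part and $[u]=1$ on the second. For $n_i\le N_i$, the identity $\log N_i=\sum_{d\mid n_i}\Lambda(d)+\log(N_i/n_i)$ reads
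\[
\log N_i=\sigma\big\{u:\ n_i=a_i[u]\text{ for an integer }a_i\text{ with }u\le N_i/a_i\big\}.
\]
For each $n\in\S_1\cdots\S_k$, fix a factorization $n=n_1\cdots n_k$ with $n_i\in\S_i$, and multiply these $k$ identities. The integer $m=a_1\cdots a_k$ and the point $(u_1,\dots,u_k)$ together determine $n$. Therefore
\[
|\S_1\cdots\S_k|\prod_i\log N_i\le\sum_m\sigma^{\otimes k}(\mathcal D(m)),\qquad\mathcal D(m):=\bigcup_a\prod_i[0,N_i/a_i].
\]
Here $m$ runs over all integers composed of primes in $\bigcup_iQ_i$, and $a$ runs over the colourings of $m$.

Every non-empty section of $\mathcal D(m)$ parallel to an axis is an interval $[0,t]$, and $\sigma([0,t])\ll t$. So we may replace $\sigma$ by Lebesgue measure one coordinate at a time, losing only a constant factor. The boxes belonging to one cell lie in a single box of volume at most $e^kN_1\cdots N_k/m$. Thus
\[
|\S_1\cdots\S_k|\ll F\sum_m\frac{V(m)}m.
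\]

Finally, write $m$ as the product of a squarefree integer and a squarefull integer $b$, and use Lemma \ref{Vprops}(i). We have $V(b)\le\tau_k(b)$, where $\tau_k$ is the $k$-fold divisor function, and $\sum_b\tau_k(b)/b\ll1$. This restricts the sum to squarefree $m$.
\end{proof}

\section*{Index of symbols}
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lp{6.8cm}l}
\hline
\textbf{Symbol}&\textbf{Meaning}&\textbf{Definition}\\\hline
$U_Q(N)$&Sieve prediction for $|\S_Q(N)|$&Section 1\\
$\rho,\ D_j,\ \lambda_j$&Scales and their reciprocal sums&Section 1\\
$W_j,\ M,\ \Phi_k$&The Poisson walk, its maximum, and $\E k^{-M}$&\eqref{walk}\\
$\pi,\ x,\ \Psi,\ \Gamma$&Flags, intensities and the max--min problem&Section 1\\
$r_k(N),\ \delta_k$&Normalized table size and critical density&Section 1\\
$w,\ w_\pi$&Weights of a colouring and of its class&Notation\\
$t_i,\ s_i$&Last dense scale of $Q_i$, and $\max(t_i-J,0)$&Sections 2, 3\\
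$R$&Weighted number of close colourings&Section 3\\
$V(m)$&Number of cells of colourings of $m$&Section 4\\
$T_h$&Times at which the walk is within $h$ of $M$&Theorem \ref{repulsion}\\\hline
\end{tabular}
\end{center}

\end{document}
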